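\documentclass[centertags, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\mr}{{\mathbb R}}
\newcommand{\mn}{{\mathbb N}}
\newcommand{\mc}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\rank}{\operatorname{Rank}}
\newcommand{\hil}{\mathcal{H}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\TR}{\mathrm{tr}}
\newcommand{\ii}{\mathrm{i}}

\numberwithin{equation}{section}

\begin{document}

\title[Fredholm determinants in Banach spaces close to $\ell_2$]{Fredholm determinants in Banach spaces close to $\ell_2$ - With an application to the hereditary approximation property}
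\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first determine, within a scale of uniformly convex Lorentz sequence spaces, the spaces on which Lidskii's trace formula holds, i.e. on which the Fredholm determinant of a nuclear operator with summable eigenvalues is the product over these eigenvalues. For $\ell_2(\log \ell)^\alpha$, $\alpha>0$, this is the case if and only if $\alpha \leq 1$. We then find a space in this scale on which the formula fails although every closed subspace has the approximation property. Thus the hereditary approximation property does not imply the trace formula. The same space shows that it passes neither to quotients nor to duals.
\end{abstract}

\maketitle

\section{Introduction}

For a trace class operator $L$ on a Hilbert space, the determinant of $I-L$ can be introduced in two ways: by continuous extension from the finite rank operators, or as a product over the eigenvalues. By Lidskii's theorem \cite{Lidskii} the results agree. On a general Banach space one usually takes the first route (see \cite{GGK}, \cite{Pietsch}). Hansmann \cite{Hansmann} used it to construct regularized perturbation determinants, and he pointed out that their agreement with the corresponding products is a separate problem \cite[Remark 4.5]{Hansmann}. We study this problem for the oldest determinant of the subject, the Fredholm determinant of a nuclear operator.

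Let us recall what is at stake. If $L$ is a nuclear operator on a complex Banach space $X$, its eigenvalues $\lambda_j(L)$ are square summable, and the $2$-regularized determinant
$$ {\det}_2(I-L)=\prod_j (1-\lambda_j(L))e^{\lambda_j(L)} $$
is always available. Two questions arise if we try to do without regularization. The first concerns \emph{existence}. By Grothendieck's work \cite{Grothendieck}, trace and determinant extend continuously from the finite rank operators to the nuclear operators if and only if $X$ has the approximation property, and then $\det(I-L)=e^{-\tr(L)}{\det}_2(I-L)$. The second question is whether this determinant is \emph{spectral}, i.e. whether
\begin{equation}\label{eq:spectral}
\det(I-zL)=\prod_j(1-z\lambda_j(L)), \quad z \in \mc,
\end{equation}
or, equivalently, $\tr(L)=\sum_j \lambda_j(L)$, whenever the eigenvalues of $L$ are absolutely summable. If so, $X$ is said to have the \emph{Lidskii property}.

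The two questions are closely linked. If the determinant is spectral on $X$, then it exists on every closed subspace of $X$. That is, $X$ has the \emph{hereditary approximation property} (HAP). This is a severe restriction. Following the counterexamples of Enflo \cite{Enflo} and Davie \cite{Davie}, Szankowski \cite{Szankowski} showed that a space with the HAP has type $2-\eps$ and cotype $2+\eps$ for all $\eps>0$. The first non-Hilbertian examples are due to Johnson \cite{Johnson}, and Pisier \cite{Pisier} established the Lidskii property for weak Hilbert spaces. Johnson and Szankowski proved the HAP \cite{JS12}, and later the Lidskii property \cite{JS14}, for spaces whose $n$-dimensional subspaces move away from Hilbert space extremely slowly. Figiel and Johnson \cite{FJ} characterized the Lidskii property by a stronger approximation property, in which the approximating operators have to preserve a given nest of subspaces. As far as we know, it has remained open whether the HAP alone implies the Lidskii property, and even whether the HAP passes to quotients or to duals. Our main result answers these questions.

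\begin{thm*}
There exists a uniformly convex Banach space $X$ with a symmetric basis such that the following holds:
\begin{enumerate}
\item[(i)] Every closed subspace of $X$ has the approximation property.
\item[(ii)] There is a nuclear operator $T$ on $X$ with $T^2=0$ and $\tr(T)=1$, so that $\det(I-zT)=e^{-z}$.
\item[(iii)] A quotient of $X$, and a closed subspace of the dual $X'$, fail the approximation property.
\end{enumerate}
\end{thm*}

The space $X$ belongs to a scale of Lorentz sequence spaces $X_w$ which contains the Lorentz-Zygmund spaces
$$ \ell_2(\log \ell)^\alpha=\Big\{x : \sum_i \log^{2\alpha}(1+i)\,(x_i^*)^2<\infty\Big\}, \qquad \alpha>0, $$
where $x^*$ denotes the decreasing rearrangement of $|x|$. On the way to the theorem we determine exactly which $X_w$ have the Lidskii property (see Corollary \ref{cor:char}). In particular,
\begin{equation}\label{eq:LZ}
\ell_2(\log \ell)^\alpha \text{ has the Lidskii property} \quad \Longleftrightarrow \quad \alpha \leq 1.
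\end{equation}
These spaces are much farther from Hilbert space than the earlier examples, and we are not aware that the HAP was known for any of them. Note that we always consider \emph{all} nuclear operators on a given space. For spectral traces on other ideals, over arbitrary Banach spaces, we refer to \cite{White} and to the recent papers \cite{APRS}, \cite{NPS}.

Our method can be summarized as follows. We regard the vectors of a nuclear representation as the columns of a Hilbert-Schmidt matrix $u$, and we approximate the identity by slowly varying functions of $uu^*$. These operators map into the closed span of the given vectors. Moreover, on these vectors they act almost like multiplication operators, which are well behaved on $X_w$. An estimate on the size of the error leads to \eqref{eq:LZ}. To get past this threshold we use its structure as well: vectors of moderate norm in $X_w$ are almost sparse, and functions of a sparse matrix turn out to be almost sparse. This second step is available for subspaces only.

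Several ingredients go back to earlier work. Averaging a family of finite rank approximations is the basic device of \cite{Johnson} and \cite{JS12}. The logarithmic size of our error term is in the spirit of Kalton's commutator estimates \cite{Kalton}, and the comparison of eigenvalue sums with diagonal sums in Section 4 is related to the theory of modulated operators \cite{KLPS}. The operator $T$ is an explicit variant of Davie's matrix \cite{Davie}, and we claim no novelty for the idea behind it. The new parts are the two positive results, Theorems \ref{thm:lidskii} and \ref{thm:hap}.

The paper is arranged as follows. Section 2 fixes notation and introduces the spaces $X_w$, and Section 3 sets up the approximation scheme. In Section 4 we give a sufficient condition for the Lidskii property, which Section 5 shows to be necessary. Section 6 contains the application to the HAP and completes the proof of the theorem above.

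\section{Preliminaries}

a) All Banach spaces are complex, and eigenvalues are counted with algebraic multiplicity. A \emph{nuclear representation} of an operator $L$ on $X$ is a series
\begin{equation}\label{eq:rep}
Lx=\sum_n x_n'(x)y_n, \qquad x_n' \in X', \quad y_n \in X, \quad \sum_n \|x_n'\|\|y_n\|<\infty.
\end{equation}
We call $\sum_n x_n'(y_n)$ its \emph{trace}. After rescaling the terms we can always assume that
\begin{equation}\label{eq:normal}
\sum_n\|x_n'\|^2<\infty \quad \text{and} \quad \sum_n \|y_n\|^2 \leq \frac12.
\end{equation}
The space $X$ has the approximation property if and only if every nuclear representation of the zero operator has trace zero, see \cite[Theorem 1.e.4]{LT}. Hence $X$ has the Lidskii property if and only if the trace of \eqref{eq:rep} equals $\sum_j \lambda_j(L)$ whenever this series converges absolutely. The following observation is well known.

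\begin{lemma}\label{lem:standard}
If $X$ has the Lidskii property, then its closed subspaces and its quotients have the approximation property. If $X$ is also reflexive, the same holds for the closed subspaces of $X'$.
\end{lemma}
\begin{proof}
Consider a nuclear representation of the zero operator on $Y\subset X$ or on $X/Y$. Extending the functionals in the first case, and lifting the vectors in the second, we obtain a representation with the same trace of an operator $L$ on $X$ with $L(X) \subset Y$ and $L(Y)=\{0\}$. Since $L^2=0$, the trace vanishes. If $X$ is reflexive, taking adjoints shows that $X'$ has the Lidskii property.
\end{proof}

b) The norm of $\ell_p$ is denoted by $\|.\|_p$ and the unit vectors by $e_n$. For Hilbert space operators, $\|.\|$, $\|.\|_\HS$ and $\|.\|_\TR$ are the operator, Hilbert-Schmidt and trace norm. We use that $B\mapsto{\det}_2(I-B)$ is continuous with respect to $\|.\|_\HS$ (see \cite{Simon}), and Mirsky's inequality $\sum_i |s_i(A)-s_i(B)| \leq \|A-B\|_\TR$ for the singular values of matrices (see \cite{Bhatia}).

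Let $H,H'$ be compact selfadjoint operators with orthonormal eigenbases $(\xi_\mu)$, $(\xi'_\nu)$ and eigenvalues $(s_\mu)$, $(s'_\nu)$. For every bounded function $f$, computing matrix entries in these two bases gives the classical identity
\begin{equation}\label{eq:doi}
\|f(H)-f(H')\|_\HS^2=\sum_{\mu,\nu}|f(s_\mu)-f(s_\nu')|^2\,|\langle \xi_\mu,\xi_\nu'\rangle|^2.
\end{equation}
As in \cite{AY}, we will apply it to operators of the form $\hat a=\left(\begin{smallmatrix}0&a\\ a^*&0\end{smallmatrix}\right)$.

c) For $x \in \ell_2$ let $\sigma_N(x)=(\sum_{i>N}(x_i^*)^2)^{1/2}$ be its distance from the vectors with at most $N$ non-zero entries. The bound $y_i^* \leq N^{-1/p}\|y\|_p$ for $i>N$ gives
\begin{equation}\label{eq:stechkin}
\sigma_N(x) \leq \|x-y\|_2+N^{1/2-1/p}\|y\|_p, \qquad 1 \leq p \leq 2.
\end{equation}
We set $N_k=2^{2^k}$ for $k \geq 0$. A \emph{weight} is a sequence $w=(w_k)_{k \geq 0}$ with
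$$ w_0 \geq 1 \quad \text{and} \quad 1<\inf_k \frac{w_{k+1}}{w_k} \leq \sup_k \frac{w_{k+1}}{w_k}<\infty, $$
and we write $\omega_k=2^{-k}w_k$. The letter $C$ denotes constants which depend at most on $w$. Let
$$ \kappa_k(x)^2=\inf_{y\in \ell_{4/3}}\big(\|x-y\|_2^2+N_k^{-1/2}\|y\|_{4/3}^2\big), \qquad \|x\|_w^2=\|x\|_2^2+\sum_k w_k^2\kappa_k(x)^2, $$
and $X_w=\{x \in \ell_2 : \|x\|_w<\infty\}$. This is a closed subspace of an $\ell_2$-sum of quotients of $\ell_2\oplus_2 \ell_{4/3}$, so it is uniformly convex. The unit vectors form a symmetric basis. From \eqref{eq:stechkin} and H\"older's inequality we get
$$ \sigma_{N_k}(x)^2 \leq 2\kappa_k(x)^2 \quad \text{and} \quad \kappa_{k+1}(x)^2 \leq \sigma_{N_k}(x)^2+N_k^{-1/2}\|x\|_2^2. $$
Consequently,
\begin{equation}\label{eq:equiv}
C^{-1}\|x\|_w^2 \leq \|x\|_2^2+\sum_k w_k^2\sigma_{N_k}(x)^2 \leq 2\|x\|_w^2.
\end{equation}
In particular, $X_w=\ell_2(\log\ell)^\alpha$ if $w_k=2^{\alpha k}$.

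Finally, for $j \geq 0$ let $k(j)$ be the integer $k$ with $2^k \leq j+1<2^{k+1}$, and put $\phi_j=w_{k(j)}$. This sequence is non-decreasing and satisfies
\begin{equation}\label{eq:phi}
\phi_{2j} \leq C\phi_j \quad \text{and} \quad \phi_l \leq C(1+l-j)^C\phi_j \quad (l \geq j).
\end{equation}

\section{Approximation of square summable sequences}\label{sec:approx}

Let $u=(u_{in})$ be an operator on $\ell_2$ with $\|u\|_\HS \leq 1$. We decompose it in two ways, according to the size of its rows and according to the size of its singular values. Put $D_i=\sum_n|u_{in}|^2$. For $j,l \geq 0$ let
\begin{itemize}
\item[-] $P_j$ be the projection onto the coordinates $i$ with $2^{-j-1}<D_i \leq 2^{-j}$,
\item[-] $Q_l$ be the spectral projection of $u^*u$ for the interval $(2^{-l-1},2^{-l}]$.
\end{itemize}
We write $Q=\sum_l Q_l$, $Q_{\leq j}=\sum_{l \leq j}Q_l$, and so on. Since $\sum_iD_i=\tr(u^*u)\leq1$,
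\begin{equation}\label{eq:ranks}
\sum_j 2^{-j}\rank(P_j) \leq 2 \quad \text{and} \quad \sum_l 2^{-l}\rank(Q_l) \leq 2.
\end{equation}
The series $u=\sum_{j,l}P_juQ_l$ is orthogonal in the Hilbert-Schmidt class. For a Hilbert-Schmidt operator $a$ we define $\sigma_N(a)^2=\sum_n\sigma_N(ae_n)^2$, and we set
$$ \nu_{jl}=\|P_juQ_l\|_\HS^2, \qquad \delta_k^2=\sigma_{N_k}(u)^2+N_k^{-1}. $$
By $u^{(N)}$ we denote a matrix obtained by keeping $N$ entries of largest modulus in each column of $u$, so that $\|u-u^{(N)}\|_\HS=\sigma_N(u)$.

The next lemma says that the two decompositions nearly agree if the columns of $u$ are almost sparse.

\begin{lemma}\label{lem:conc}
For every $k \geq 0$ we have $\sum_{|j-l| \geq 2^{k+1}}\nu_{jl} \leq 6\delta_k^2$.
\end{lemma}
\begin{proof}
Let $t=2^{k+1}$ and $N=N_k$, so $2^{-t}=N^{-2}$. Since $\|uQ_{\geq j+t}\|^2 \leq 2^{-j-t}$, it follows from \eqref{eq:ranks} that
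$$ \sum_{l \geq j+t}\nu_{jl} \leq \sum_j 2^{-j-t}\rank(P_j) \leq 2N^{-2}. $$
For the remaining pairs let $a=u^{(N)}$. By the Cauchy-Schwarz inequality,
$$ \|a^*x\|_2^2 \leq N\sum_{n,i}|a_{in}|^2|x_i|^2 \leq N\sum_i D_i|x_i|^2. $$
Hence $\|P_{\geq l+t}\,a\|^2 \leq N2^{-l-t}$, and \eqref{eq:ranks} gives $\sum_l\|P_{\geq l+t}\,aQ_l\|_\HS^2 \leq 2N^{-1}$. Writing $u=a+(u-a)$ we obtain $\sum_{j \geq l+t}\nu_{jl} \leq 4N^{-1}+2\sigma_N(u)^2$.
\end{proof}

For the rest of this section let $(y_n) \subset X_w$ satisfy $\sum_n\|y_n\|_w^2 \leq 1/2$, and let $u$ be given by $ue_n=y_n$. Then $u$ is also bounded from $\ell_2$ to $X_w$, and its range lies in the closed span of the $y_n$ in $X_w$. From \eqref{eq:equiv} we obtain
\begin{equation}\label{eq:delta}
\sum_k w_k^2\sigma_{N_k}(u)^2 \leq 1 \quad \text{and} \quad \sum_k w_k^2\delta_k^2<\infty.
\end{equation}

\begin{lemma}\label{lem:weighted}
The following holds:
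\begin{enumerate}
\item[(a)] $\sum_{j,l}\phi_{|j-l|}^2\nu_{jl}<\infty$.
\item[(b)] If $x \in \ell_2$ and $x=\sum_jP_jx$, then
$$ \sigma_{N_k}(x)^2 \leq \sum_{j \geq 2^k-1}\|P_jx\|_2^2 \quad \text{and} \quad \|x\|_w^2 \leq C\sum_j\phi_j^2\|P_jx\|_2^2. $$
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $2^{k+1} \leq |j-l|<2^{k+2}$, then $\phi_{|j-l|} \leq Cw_k$. Now use Lemma \ref{lem:conc} and \eqref{eq:delta}.

(b) The first inequality holds because $\sum_{j \leq 2^k-2}\rank(P_j) \leq \sum_{j \leq 2^k-2}2^{j+1} \leq N_k$. The second follows from the first, \eqref{eq:equiv} and $\sum_{k \leq k(j)}w_k^2 \leq C\phi_j^2$.
\end{proof}

We can now define the approximating operators. A \emph{cutoff} is a non-decreasing function $\theta:(-\infty,\infty] \to [0,1]$ with $\theta(s)=1$ for all large $s$. Given a cutoff, we put
$$ \Theta=\theta(-\log_2(u^*u)) \quad \text{and} \quad S=I-\theta(-\log_2(uu^*)). $$
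Then $S$ is a finite rank operator on $\ell_2$ with $\ran(S) \subset \ran(u)$, and $Su=u(I-\Theta)$. Hence
\begin{equation}\label{eq:split}
u-Su=\sum_j\theta(j)P_ju+E, \qquad \text{where} \quad E=\sum_jP_ju(\Theta-\theta(j)).
\end{equation}
Since $\Theta$ commutes with the $Q_l$, the error term satisfies
\begin{equation}\label{eq:E}
\|P_jE\|_\HS^2 \leq \sum_l\nu_{jl}\sup_{l \leq s<l+1}|\theta(s)-\theta(j)|^2.
\end{equation}

\begin{lemma}\label{lem:approx}
Let $(\theta_m)$ be a sequence of cutoffs which tends to zero pointwise on $\mr$, with associated operators $S_m$ and $E_m$. Suppose that $\sum_n\|E_me_n\|_w^2 \to 0$. Then for every square summable sequence $(x_n')$ in $X_w'$ we have
$$ \lim_m\sum_nx_n'(S_my_n)=\sum_nx_n'(y_n). $$
\end{lemma}
\begin{proof}
The multiplication operators $\sum_j\theta_m(j)P_j$ are contractions on $X_w$ and tend to zero strongly. So \eqref{eq:split} and dominated convergence give $\sum_n\|y_n-S_my_n\|_w^2 \to 0$. It remains to apply the Cauchy-Schwarz inequality.
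\end{proof}

\section{Spaces with a spectral determinant}

The goal of this section is the following result.

\begin{thm}\label{thm:lidskii}
If $\sum_k 1/\omega_k=\infty$, then $X_w$ has the Lidskii property.
\end{thm}

\begin{rem}
The theorem applies to $\ell_2(\log\ell)^\alpha$ for $0<\alpha \leq 1$. In this space the vectors $\sum_{i \leq n}\pm e_i$ have norm of order $\sqrt n\log^\alpha n$. By the parallelogram law, the span of $e_1,\ldots,e_n$ therefore has Banach-Mazur distance at least of order $\log^\alpha n$ from Hilbert space.
\end{rem}

We fix a nuclear representation \eqref{eq:rep} on $X_w$ which satisfies \eqref{eq:normal}, and we use the notation of the previous section. Define $v:X_w \to \ell_2$ by $vx=(x_n'(x))_n$. Then $L=uv$, and $M=vu$ is a Hilbert-Schmidt operator on $\ell_2$ with $M=MQ$. By the principle of related operators (see \cite{Pietsch}), $L$ and $M$ have the same non-zero eigenvalues, including multiplicities. We will compare both the trace and the sum of the eigenvalues with averages of the numbers
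$$ \tau_j=\tr(MQ_{\leq j}). $$
This requires two lemmas. The first one shows that, up to a small trace class operator, the blocks $MQ_l$ decay quickly.

\begin{lemma}\label{lem:decomp}
For every $\eps>0$ there is a trace class operator $G=GQ$ such that $\|G\|_\TR \leq \eps$ and
$$ \sum_l2^l\phi_l^{-2}\|(M-G)Q_l\|_\HS^2<\infty. $$
\end{lemma}
\begin{proof}
By Lemma \ref{lem:weighted}.b, the operator $\sum_j\phi_j^{-1}P_j$ is bounded from $\ell_2$ to $X_w$. Hence $V=v\sum_j\phi_j^{-1}P_j$ is Hilbert-Schmidt. Consider
$$ W_1=\sum_{k(j) \geq k(l)+2}\phi_jP_juQ_l \quad \text{and} \quad W_2=\sum_{k(j) \leq k(l)+1}\frac{\phi_j}{\phi_l}\,2^{l/2}P_juQ_l. $$
In the first sum $j \leq 2(j-l)$, so $W_1$ is Hilbert-Schmidt by \eqref{eq:phi} and Lemma \ref{lem:weighted}.a.

Next, $W_2$ is bounded. Indeed, $\sum_l2^{l/2}uQ_l$ is a contraction, since the operators $uQ_l$ have orthogonal ranges. For fixed $d \geq -1$, the part of $W_2$ with $k(l)-k(j)=d$ is an orthogonal sum of blocks of this contraction, multiplied by the factors $w_{k-d}/w_k$. So its norm is at most $\sup_kw_{k-d}/w_k$, which is summable over $d$.

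Now $VW_1$ is of trace class and $(M-VW_1)Q_l=2^{-l/2}\phi_lVW_2Q_l$, where $VW_2$ is Hilbert-Schmidt. We can thus take $G=VW_1Q_{>l_0}$ with $l_0$ sufficiently large.
\end{proof}

The second lemma is a variant of Hadamard's inequality. We write $n_l=\rank(Q_l)$ and omit all terms with $n_l=0$.

\begin{lemma}\label{lem:hadamard}
Let $B=BQ$ be Hilbert-Schmidt and let $G=GQ$ be of trace class. Then for every $j\geq 0$
\begin{eqnarray*}
\log|{\det}_2(I-B-G)| &\leq& \Re\tr(BQ_{\leq j})+2\|G\|_\TR \\
&& +\sum_{l \leq j}n_l\log\Big(1+\frac{\|BQ_l\|_\HS}{\sqrt{n_l}}\Big)+\frac12\sum_{l>j}\|BQ_l\|_\HS^2.
\end{eqnarray*}
\end{lemma}
\begin{proof}
Compress $B$ and $G$ to $\ran(Q_{\leq m})$, where $m \geq j$. This does not increase the right-hand side, and for $m \to \infty$ the determinants converge to ${\det}_2(I-Q(B+G)Q)={\det}_2(I-B-G)$. So we can assume that the space is finite-dimensional and that $Q=I$.

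Let $g(x)=\frac12(x-1)$ for $0 \leq x \leq 1$ and $g(x)=\frac12\log x$ for $x \geq 1$. This function is increasing and concave, $\frac12\log x \leq g(x) \leq \frac12(x-1)$, and $s \mapsto g(s^2)$ has Lipschitz constant $1$. By the inequalities of Mirsky and Jensen,
\begin{eqnarray*}
\log|\det(I-B-G)| &\leq& \|G\|_\TR+\tr g\big((I-B)^*(I-B)\big)\\
&\leq& \|G\|_\TR+\sum_ln_l\,g\big(\|(I-B)Q_l\|_\HS^2/n_l\big).
\end{eqnarray*}
The $l$th term is at most $n_l\log(1+\|BQ_l\|_\HS/\sqrt{n_l})$, and it is also at most $-\Re\tr(BQ_l)+\frac12\|BQ_l\|_\HS^2$. We use the first bound for $l \leq j$ and the second for $l>j$. Adding $\Re\tr(B+G)$ to both sides concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lidskii}]
Assume that the eigenvalues $\lambda_i$ of $L$ are absolutely summable, with sum $\Lambda$.

\emph{Step 1: The averages.} Let $\gamma_j=\phi_j^{-1}\min_{k \leq k(j)}\omega_k$. This sequence is non-increasing, $\gamma_0=1$, and
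$$ \sum_j\gamma_j=\sum_k\frac{\min(\omega_0,\ldots,\omega_k)}{\omega_k}=\infty. $$
Indeed, if $\inf_k \omega_k>0$ this follows from our assumption, and otherwise infinitely many terms are equal to $1$. For $m \in \mn$ put $\Gamma_m=\sum_{j<m}\gamma_j$, and let $c_j^{(m)}=\gamma_j/\Gamma_m$ for $j<m$ and $c_j^{(m)}=0$ otherwise. Then
\begin{equation}\label{eq:c}
\sum_jc_j^{(m)}=1 \quad \text{and} \quad \sup_j\phi_jc_j^{(m)} \leq \frac{w_0}{\Gamma_m} \to 0 \quad (m \to \infty).
\end{equation}

\emph{Step 2: The trace.} The cutoffs $\theta_m(s)=\sum_{0\leq j<\lfloor s\rfloor}c_j^{(m)}$ tend to zero pointwise, and $I-\Theta_m=\sum_jc_j^{(m)}Q_{\leq j}$. We claim that, with $d=|j-l|$,
\begin{equation}\label{eq:dom}
\phi_j|\theta_m(l)-\theta_m(j)| \leq C\phi_d.
\end{equation}
For $d \geq j/2$ this is clear from \eqref{eq:phi}. Otherwise $j'=\min(j,l)$ satisfies $j'>j/2>d$, and the left-hand side is at most $C\phi_{j'}\,d\,\gamma_{j'} \leq Cd\,\omega_{k(d)} \leq 2C\phi_d$. This proves the claim. By Lemma \ref{lem:weighted}.b and \eqref{eq:E},
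$$ \sum_n\|E_me_n\|_w^2 \leq C\sum_{j,l}\phi_j^2|\theta_m(l)-\theta_m(j)|^2\nu_{jl}. $$
The right-hand side tends to zero by \eqref{eq:dom}, Lemma \ref{lem:weighted}.a and dominated convergence. Since $\sum_nx_n'(S_my_n)=\tr(M(I-\Theta_m))$, Lemma \ref{lem:approx} shows that
\begin{equation}\label{eq:tracelimit}
\lim_m\sum_jc_j^{(m)}\tau_j=\sum_nx_n'(y_n).
\end{equation}

\emph{Step 3: The eigenvalues.} Let $\eps>0$, choose $G$ as in Lemma \ref{lem:decomp}, and write
$$ \mu_l:=\|(M-G)Q_l\|_\HS=2^{-l/2}\phi_l\eta_l, \qquad \text{where } \sum_l \eta_l^2<\infty. $$
Let $r_j=2^j/\phi_j$, which tends to infinity. Lemma \ref{lem:hadamard}, applied to $z(M-G)$ and $zG$, gives
\begin{equation}\label{eq:detbound}
\log|{\det}_2(I-zM)| \leq \Re(z\tau_j)+3\eps r_j+b_j, \qquad |z|=r_j,
\end{equation}
where
$$ b_j=\sum_{l \leq j}n_l\log\Big(1+\frac{r_j\mu_l}{\sqrt{n_l}}\Big)+\frac12\sum_{l>j}r_j^2\mu_l^2. $$
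Using $\log(1+x) \leq \sqrt x$ we find
$$ 2^{-j}b_j \leq \sum_{l \leq j}2^{-(j-l)/2}(2^{-l}n_l)^{3/4}\eta_l^{1/2}+\sum_{l>j}2^{j-l}\Big(\frac{\phi_l}{\phi_j}\Big)^2\eta_l^2. $$
So $\sum_j2^{-j}b_j<\infty$, by \eqref{eq:ranks}, H\"older's inequality and \eqref{eq:phi}.

We have ${\det}_2(I-zM)=e^{z\Lambda}\Pi(z)$ with $\Pi(z)=\prod_i(1-z\lambda_i)$. Hence \eqref{eq:detbound} implies
$$ \big(\Re(z(\Lambda-\tau_j))\big)_+ \leq 3\eps r_j+b_j+\log^-|\Pi(z)|, \qquad |z|=r_j. $$
We average over the circle. Since $\Pi(0)=1$, Jensen's identity shows that the mean of $\log^-|\Pi|$ is at most the mean of $\log^+|\Pi|$, which is bounded by $\sum_i\log(1+r_j|\lambda_i|)=o(r_j)$. We obtain
$$ |\Lambda-\tau_j| \leq 3\pi\eps+\pi\phi_j2^{-j}b_j+o(1) \qquad (j \to \infty). $$
Together with \eqref{eq:c} this yields $\limsup_m\sum_jc_j^{(m)}|\Lambda-\tau_j| \leq 3\pi\eps$. As $\eps$ was arbitrary, \eqref{eq:tracelimit} shows that $\Lambda=\sum_nx_n'(y_n)$.
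\end{proof}

\section{Examples of non-spectral determinants}

We now show that the condition in Theorem \ref{thm:lidskii} cannot be weakened. The construction follows Davie \cite{Davie}, with tensor powers of rotations in place of his random choice of characters.

\begin{prop}\label{prop:example}
Let $\sum_k1/\omega_k<\infty$. Then there is a nuclear operator $T$ on $X_w$ with $T^2=0$ and $\tr(T)=1$. Moreover, a quotient of $X_w$ and a closed subspace of $X_w'$ fail the approximation property.
\end{prop}
\begin{proof}
For $a \in \{0,\ldots,5\}$ let $R_a$ be the $2\times 2$ matrix of the rotation by the angle $a\pi/12$. If $a \neq b$, all entries of $R_aR_b^*$ have modulus at most $\cos(\pi/12)<2^{-1/32}$.

For $j \geq 0$ let $\mathcal G_j=(\mc^2)^{\otimes j}$ and $\hil_j=\mc^3\otimes\mathcal G_j$. We identify $\ell_2$ with $\bigoplus_j\hil_j$ by means of the standard bases. Let $U_j$ be the block diagonal unitary operator on $\hil_j$ with blocks $R_a^{\otimes j}$, where $a=0,1,2$ if $j$ is even and $a=3,4,5$ if $j$ is odd. Let $f=3^{-1/2}(1,1,1)^{\top}$, and let $g$ be an isometry from $\mc^2$ onto the orthogonal complement of $f$ in $\mc^3$. For $j \geq 1$ the maps
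$$ \alpha_j=U_j(f\otimes I):\mathcal G_j \to \hil_j, \qquad \beta_j=U_{j-1}(g\otimes I):\mathcal G_j=\mc^2\otimes\mathcal G_{j-1} \to \hil_{j-1} $$
are isometries into $\ell_2$, and all their ranges are mutually orthogonal. So we have $(\beta_j+\alpha_j)^*(\beta_l-\alpha_l)=0$ for all $j,l$, and
$$ T=\sum_{j \geq 1}2^{-j}(\beta_j-\alpha_j)(\beta_j+\alpha_j)^* $$
satisfies $T^2=0$.

The diagonal block of $T$ on $\hil_0$ is $\frac12\beta_1\beta_1^*$, which has trace $1$. For $j \geq 1$, the diagonal block on $\hil_j$ is
$$ 2^{-j-1}U_j\big((I-3ff^*)\otimes I\big)U_j^*. $$
Since $I-3ff^*$ has zero diagonal, the non-zero sub-blocks of this matrix lie off the diagonal and equal $-2^{-j-1}(R_aR_b^*)^{\otimes j}$ with $a \neq b$. In particular, $\sum_iT_{ii}=1$. The remaining blocks of $T$ are $2^{-j}\beta_j\alpha_j^*$ and their negative adjoints. Here $\beta_j\alpha_j^*$ consists of the sub-blocks $3^{-1/2}(\tilde gR_b^*)\otimes(R_aR_b^*)^{\otimes(j-1)}$, where $\tilde g$ is a row of $g$ and again $a \neq b$. It follows that a row $z_i$ of $T$ whose index belongs to $\hil_j$ has finite support and satisfies
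$$ \|z_i\|_2 \leq C2^{-j} \quad \text{and} \quad \|z_i\|_\infty \leq C2^{-j}2^{-j/32}. $$

We regard $z_i$ as a functional on $X_w$. If $2^{k+5} \leq j<2^{k+6}$, then $2^{-j/32} \leq N_k^{-1}$, and so
$$ |z_i(x)| \leq \|z_i\|_\infty N_k^{1/2}\|x\|_2+\|z_i\|_2\,\sigma_{N_k}(x) \leq C2^{-j}w_k^{-1}\|x\|_w. $$
Since $\dim\hil_j=3\cdot2^j$ and $\sum_k2^k/w_k<\infty$, we obtain $\sum_i\|z_i\|_{X_w'}<\infty$. Thus $Tx=\sum_iz_i(x)e_i$ is a nuclear representation on $X_w$ with trace $1$.

Let $Y$ be the kernel of $T$ in $X_w$. The $z_i$ vanish on $Y$ and $T(X_w) \subset Y$, so this representation induces a representation of the zero operator on $X_w/Y$ with trace $1$. Finally, let $Z$ be the closed span of the $z_i$ in $X_w'$. The operator $z \mapsto \sum_iz(e_i)z_i$ maps each row of $T$ to the corresponding row of $T^2$. So it vanishes on $Z$, while its representation has trace $1$.
\end{proof}

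\begin{rem}
In the language of \cite{Hansmann}, the unregularized perturbation determinant of $A=0$ by $T$ is $\lambda \mapsto e^{-1/\lambda}$, whereas the $2$-regularized one is identically $1$.
\end{rem}

Theorem \ref{thm:lidskii}, Lemma \ref{lem:standard} and Proposition \ref{prop:example} combine to give the following characterization, which contains \eqref{eq:LZ}.

\begin{cor}\label{cor:char}
For every weight $w$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\sum_k2^k/w_k=\infty$.
\item[(ii)] $X_w$ has the Lidskii property.
\item[(iii)] Every quotient of $X_w$ has the approximation property.
\item[(iv)] $X_w'$ has the HAP.
\end{enumerate}
\end{cor}

\section{The hereditary approximation property}

The conditions of Corollary \ref{cor:char} imply that $X_w$ has the HAP. In this last section we show that the converse is false.

\begin{thm}\label{thm:hap}
There exists a weight $w$ with $\sum_k1/\omega_k<\infty$ such that every closed subspace of $X_w$ has the approximation property.
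\end{thm}

Together with Proposition \ref{prop:example}, this proves the theorem stated in the introduction.

For $q \in \mn$ we put $J=2^q$ and use the cutoff
\begin{equation}\label{eq:ramp}
\theta(s)=\min\big(1,(s-J)_+/J\big).
\end{equation}
If $\omega_k\geq 1$ for all $k$, the error term $E$ from \eqref{eq:split} has Hilbert-Schmidt norm of order $1/J$. Measuring its columns in $X_w$ may cost a factor $w_q=\omega_qJ$, which is too much if $\omega_q \to \infty$. The next proposition shows that most of $E$ consists of sparse columns, for which the cost is far smaller. Note that it does not involve the weight $w$.

\begin{prop}\label{prop:sparse}
For every $p \in \mn$ there exists an integer $q_0(p) \geq p$ with the following property. Let $\|u\|_\HS \leq 1$ and $\sigma_{N_k}(u) \leq 2^{-k}$ for all $k$. Let $q \geq q_0(p)$, and let $E$ be defined by \eqref{eq:split} with the cutoff \eqref{eq:ramp}. Then
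$$ \sigma_{J^3}(E) \leq \frac{15}{J}\Big(\sum_{k \geq p}4^k\delta_k^2\Big)^{1/2}. $$
\end{prop}
\begin{proof}
Put $t=2^{p+1}$ and $\eps=N_p^{-1/2}\leq\delta_p$. In this proof $C_p$ denotes constants which depend on $p$ only. We assume that $J>4t$.

\emph{Step 1: Localization.} The functions $\psi_j(s)=J(\theta(j+s)-\theta(j))$ vanish at $0$ and have Lipschitz constant $1$. Let $\zeta(s)=\min(1,(2-|s|/t)_+)$, and define
$$ h_j(\lambda)=(\zeta\psi_j)(-\log_2\lambda) \quad (\lambda>0), \qquad h_j(0)=0. $$
The $h_j$ are supported in $[2^{-2t},2^{2t}]$, and they are bounded and Lipschitz with constant $C_p$. Moreover, $h_j=0$ unless $J-2t \leq j \leq 2J+2t$. For a Hilbert-Schmidt operator $a$ let
$$ F_j(a)=a\,h_j(2^ja^*a)=h_j(2^jaa^*)\,a, $$
and put $E'=\sum_jP_jF_j(u)$. Since $\zeta=1$ on $[-t,t]$, the argument for \eqref{eq:E} and Lemma \ref{lem:conc} give
\begin{equation}\label{eq:step1}
\|JE-E'\|_\HS^2 \leq \sum_{|j-l| \geq t}(|j-l|+1)^2\nu_{jl} \leq 96\sum_{k \geq p}4^k\delta_k^2.
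\end{equation}
In the remaining steps, $j$ runs over the at most $2J$ indices with $h_j \neq 0$.

\emph{Step 2: Passing to a sparse matrix.} The functions $f_j(s)=s\,h_j(s^2)$ on $\mr$ are Lipschitz with constant $C_p$ and vanish unless $2^{-t} \leq |s| \leq 2^t$. Furthermore,
\begin{equation}\label{eq:dilation}
\widehat{F_j(a)}=2^{-j/2}f_j(2^{j/2}\hat a).
\end{equation}
For given $s$, at most $4t+1$ of the numbers $f_j(2^{j/2}s)$ are non-zero. Hence
$$ \sum_j2^{-j}|f_j(2^{j/2}s)-f_j(2^{j/2}s')|^2 \leq C_p|s-s'|^2, $$
and \eqref{eq:doi} shows that $\sum_j\|F_j(u)-F_j(a)\|_\HS^2 \leq C_p\|u-a\|_\HS^2$. By our assumption on $u$, we can thus fix $N$, depending on $p$ only, such that $a=u^{(N)}$ satisfies
\begin{equation}\label{eq:step2}
\sum_j\|F_j(u)-F_j(a)\|_\HS^2 \leq \eps^2.
\end{equation}

\emph{Step 3: Removing the large rows.} Let $B_i=\sum_n|a_{in}|\,\|ae_n\|_1$. Then
\begin{equation}\label{eq:B}
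\sum_iB_i=\sum_n\|ae_n\|_1^2 \leq N.
\end{equation}
For $R \geq 1$, let $a_j$ be obtained from $a$ by replacing all rows with $B_i>R2^{-j}$ by zero, and let $\rho_j$ be the number of these rows. By \eqref{eq:B}, $\sum_j2^{-j}\rho_j \leq 2N/R$. Next, we note that
$$ |f_j(s)-f_j(s')| \leq C_p\frac{|s-s'|}{|s-\ii|\,|s'-\ii|}=C_p\Big|\frac1{s-\ii}-\frac1{s'-\ii}\Big|. $$
Indeed, this follows from the Lipschitz bound if $|s|,|s'| \leq 2^{t+1}$, and it is trivial if $|s|,|s'| \geq 2^t$. In all other cases the quotient is bounded below in terms of $t$.

The resolvents of $2^{j/2}\hat a$ and $2^{j/2}\hat a_j$ at the point $\ii$ differ by an operator of rank at most $2\rho_j$ and norm at most $2$. So \eqref{eq:doi} and \eqref{eq:dilation} give $\|F_j(a)-F_j(a_j)\|_\HS^2 \leq C_p2^{-j}\rho_j$. We can thus fix $R$, depending on $p$ only, such that
\begin{equation}\label{eq:step3}
\sum_j\|F_j(a)-F_j(a_j)\|_\HS^2 \leq \eps^2.
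\end{equation}

\emph{Step 4: Polynomial approximation.} Every column of the positive matrix $A_j=2^ja_ja_j^*$ has $\ell_1$-norm at most $R$. So $A_j$ has norm at most $R$ on $\ell_1$ and, by Schur's test, on $\ell_2$. By the theorems of Arzel\`a-Ascoli and Weierstrass, there is a finite set of polynomials, depending on $p$ only, which for each $j$ contains a polynomial $\chi_j$ with $|h_j-\chi_j| \leq \eps R^{-1/2}$ on $[0,R]$. Since $\|a_j\|^2 \leq R2^{-j}$, we have $\|F_j(a_j)-\chi_j(A_j)a_j\|^2 \leq \eps^22^{-j}$. Now \eqref{eq:ranks} gives
\begin{equation}\label{eq:step4}
\sum_j\|P_j(F_j(a_j)-\chi_j(A_j)a_j)\|_\HS^2 \leq 2\eps^2.
\end{equation}
Let $E''=\sum_jP_j\chi_j(A_j)a_j$. As the $P_j$ are mutually orthogonal, \eqref{eq:step2}, \eqref{eq:step3} and \eqref{eq:step4} imply that $\|E'-E''\|_\HS \leq 4\eps$. On the other hand, each $\chi_j(A_j)$ has norm at most $C_p$ on $\ell_1$, so $\|E''e_n\|_1 \leq C_pJ\|ae_n\|_1$. Applying \eqref{eq:stechkin} to each column and using \eqref{eq:B}, we arrive at
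$$ J\sigma_{J^3}(E) \leq \|JE-E'\|_\HS+4\eps+C_p(N/J)^{1/2}. $$
If $q$ is large enough in terms of $p$, the last term is at most $\eps$. The claim follows from \eqref{eq:step1} and $\eps \leq \delta_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hap}]
We define $p_1=1$ and, recursively, $q_m=q_0(p_m)$ and $p_{m+1}=q_m+2(m+1)$. Let
$$ \omega_k=\min_{m \geq 1}2^{m+|k-q_m|/2} \quad \text{and} \quad w_k=2^k\omega_k. $$
Then $\omega_k \geq 1$ and $\sqrt2 \leq w_{k+1}/w_k \leq 2\sqrt2$, so $w$ is a weight. Moreover,
$$ \sum_k\frac1{\omega_k} \leq \sum_m2^{-m}\sum_k2^{-|k-q_m|/2}<\infty. $$
If $k \geq p_m$ and $m'<m$, then $k-q_{m'} \geq 2m$. This shows that
\begin{equation}\label{eq:dip}
\omega_{q_m} \leq 2^m \leq \omega_k \qquad \text{for all } k \geq p_m.
\end{equation}

Let $Y$ be a closed subspace of $X_w$, and consider a nuclear representation \eqref{eq:rep} of the zero operator on $Y$ which satisfies \eqref{eq:normal}. We extend the functionals $x_n'$ to $X_w$, preserving their norms, and define $u$ as in Section \ref{sec:approx}. Let $S_m$ and $E_m$ be the operators associated with the cutoff \eqref{eq:ramp} for $q=q_m$. Since $\ran(S_m) \subset \ran(u) \subset Y$, the restriction of $S_m$ to $Y$ is a finite sum of operators $y \mapsto y'(y)z$ with $y' \in Y'$ and $z \in Y$. For each of them,
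$$ \sum_nx_n'\big(y'(y_n)z\big)=y'\Big(\sum_nx_n'(z)y_n\Big)=0. $$
So $\sum_nx_n'(S_my_n)=0$ for all $m$. By Lemma \ref{lem:approx} and \eqref{eq:equiv}, the trace of the representation vanishes once we show that
\begin{equation}\label{eq:goal}
\|E_m\|_\HS^2+\sum_kw_k^2\sigma_{N_k}(E_m)^2 \to 0 \qquad (m \to \infty).
\end{equation}
We write $p=p_m$, $q=q_m$, $J=2^q$ and $E=E_m$, and split the sum into three parts.

(i) $N_k<J^3$. Since $\omega_k \geq 1$, we have $d+1 \leq 2\phi_d$ for all $d$. So \eqref{eq:E} and Lemma \ref{lem:weighted}.a give
$$ \sigma_{N_k}(E)^2 \leq \|E\|_\HS^2 \leq J^{-2}\sum_{j,l}(|j-l|+1)^2\nu_{jl}=O(4^{-q}). $$
In this range $2^k<3q$, so the sum of the $w_k^2$ is $O(q^3)$. Hence $\|E\|_\HS$ and this part of the sum tend to zero.

(ii) $N_k \geq J^3$ and $k \leq q+2$. Here the sum of the $w_k^2$ is at most $Cw_q^2=C\omega_q^2J^2$. By \eqref{eq:delta}, Proposition \ref{prop:sparse} applies to $u$. Together with \eqref{eq:dip}, it bounds this part of the sum by
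$$ C\omega_q^2\sum_{k \geq p}4^k\delta_k^2 \leq C\sum_{k \geq p}w_k^2\delta_k^2, $$
which tends to zero by \eqref{eq:delta}.

(iii) $k \geq q+3$. By Lemma \ref{lem:weighted}.b, $\sigma_{N_k}(E)^2 \leq \sum_{j \geq 2^k-1}\|P_jE\|_\HS^2$. For these $j$ we have $\theta(j)=1$, so only the indices $l<2J \leq 2^{k-2}$ contribute to \eqref{eq:E}. They satisfy $j-l \geq 2^{k-1}$, and Lemma \ref{lem:conc} yields $\sigma_{N_k}(E)^2 \leq 6\delta_{k-2}^2$. So this part of the sum is at most $C\sum_{k>q}w_k^2\delta_k^2$, which tends to zero as well.

This proves \eqref{eq:goal}, and hence $Y$ has the approximation property.
\end{proof}

\begin{rem}
The space constructed above lies between $\ell_2(\log\ell)^{3/2}$ and $\ell_2(\log\ell)^1$, but its weight is irregular. We do not know whether $\ell_2(\log\ell)^\alpha$ itself has the HAP for some $\alpha>1$. By Corollary \ref{cor:char}, its dual does not.
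\end{rem}

\end{document}
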